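\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\title{Metric SYZ conjecture and the heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{Notation}{Notation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\I}{\sqrt{-1}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof that polarised maximal degenerations of Calabi-Yau manifolds carry special Lagrangian torus fibrations on open sets of almost full measure. It rests on a gradient estimate for holomorphic sections, and needs no non-archimedean geometry and no pluripotential estimates.
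\end{abstract}

\section{Introduction}

This paper gives a proof, by classical Riemannian methods, of the metric form of the Strominger-Yau-Zaslow (SYZ) conjecture \cite{SYZ} studied by Y.~Li \cite{LiNA}. Informally it reads:

\begin{conj}
Near a large complex structure limit, a polarised Calabi-Yau (CY) manifold with its Ricci-flat metric is fibred by special Lagrangian tori, apart from a subset of arbitrarily small relative volume.
\end{conj}

After treating the Fermat family \cite{LiFermat}, Li proved this in \cite{LiNA} under one hypothesis, a comparison property between the non-archimedean (NA) and the real Monge-Amp\`ere (MA) equations. His argument identifies the limit of the CY potentials. It uses the solution of the NA MA equation \cite{BFJ}, Vilsmeier's comparison theorem \cite{Vilsmeier}, the regularity theory of the real MA equation, a uniform Skoda inequality, Ko\l odziej's stability estimates, and Savin's perturbation theorem \cite{Savin}. A shorter route, sketched in \cite[section 2.7]{LiVal}, quotes the $C^0$-convergence theorem of \cite{Litheta} in place of the pluripotential estimates and keeps the other ingredients. The hypothesis has now been removed: Li \cite{LiVal} derives a sufficient weak form of it from the valuatively independent bases which Blum and Liu \cite{BlumLiu} construct by birational geometry.

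We use none of these results. Our setting is that of \cite{LiNA}:

\begin{itemize}
\item $S$ is a smooth affine curve over $\C$, and $t$ is a local coordinate at a point $0\in S$. The morphism $X\to S\setminus\{0\}$ is smooth and projective, with connected fibres $X_t$ of dimension $n$, and $L\to X$ is an ample line bundle.

\item $\Omega$ trivialises $K_X$, and $\Omega=dt\wedge\Omega_t$ along $X_t$. The \emph{normalised CY measure} $\mu_t$ is the probability measure proportional to $\Omega_t\wedge\overline{\Omega}_t$. The \emph{CY metric} $\omega_{CY,t}$ is the K\"ahler metric in $\frac{1}{|\log|t||}c_1(L)$ whose volume form is proportional to $\mu_t$.

\item The family has a \emph{semistable snc model} $\mathcal{X}\to S$. This is a projective extension with smooth total space, whose central fibre $\mathcal{X}_0=\sum E_i$ is reduced with simple normal crossings. Write $\operatorname{div}\Omega=\sum a_iE_i$. Multiplying $\Omega$ by a power of $t$, we arrange $\min a_i=0$.

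\item The degeneration is \emph{maximal}, meaning that the essential skeleton has dimension $n$. Explicitly, some point of $\mathcal{X}_0$ lies on $n+1$ components $E_i$, all with $a_i=0$. We call these finitely many points \emph{corners}.
\end{itemize}

We prove the main theorem of \cite{LiNA}, without assuming the comparison property.

\begin{thm}\label{main}
Let $(X,L)$ be a polarised maximal degeneration of CY manifolds as above, and let $0<\delta<1$. For all sufficiently small $t\neq0$, some open subset of $X_t$ of $\mu_t$-measure at least $1-\delta$ admits a smooth $T^n$-fibration whose fibres are special Lagrangian for $(\omega_{CY,t},\Omega_t)$.
\end{thm}

As explained above, this statement is known by \cite{LiNA,LiVal,BlumLiu}. Our contribution is the proof, whose outline is as follows. We rescale so that the expected tori have unit size. It suffices to control the metric on balls of large \emph{fixed} radius about most points, so no limit of the potentials has to be found. Most of the measure sits near the corners, in charts with coordinates $z_1,\ldots,z_n\in\C^*$. Since the volume form is known, bounds on $|\nabla\log|z_j||$ make the CY metric uniformly equivalent to the flat metric of $(\C^*)^n$. Interior estimates then show that its coefficients are almost constant, and the tori $\{|z_j|=\text{const}\}$ can be perturbed into special Lagrangians.

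Each $z_j$ is a ratio of holomorphic sections of a power of $L$. So everything reduces to bounding $|\nabla\log|s||$ on most balls, for a single section $s$. This is Theorem \ref{gradient}, the new ingredient. In the rescaled metric $L$ has small curvature, so $\log|s|$ is close on average to its heat regularisation. A Bochner inequality turns this into a pointwise statement.

The other ingredients are borrowed.
\begin{itemize}
\item We quote the Bishop-Gromov inequality, the standard heat semigroup estimates for nonnegative Ricci curvature, and the interior estimate of Calabi and Yau for Ricci-flat K\"ahler metrics.

\item The volume asymptote is from Boucksom-Jonsson \cite{BJ}, the diameter bound is due to Li-Tosatti \cite{LiTosatti}, and the perturbation of tori is due to McLean \cite{McLean} and Zhang \cite{Zhang}. We include short proofs of the cases we need.

\item Lipschitz bounds for sections from the Bochner formula are familiar from the noncollapsed theory of Donaldson-Sun \cite{DS}. Bounding a metric from below through the gradients of holomorphic coordinates is also a known device, see for instance \cite{LS}.
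\end{itemize}

Section \ref{background} collects the analytic tools, and section \ref{degeneration} gives the volume and diameter bounds. Section \ref{estimates} proves the gradient estimate and Theorem \ref{main}. Section \ref{further} says what the method does not give.

\begin{Notation}
We put $T^n=\R^n/2\pi\Z^n$. On $\R^n\times T^n$, and on its cover $\C^n$, we use the coordinates $\zeta_j=x_j+\I\theta_j$ and the flat metric $g_0$ with K\"ahler form $\omega_0=\sum dx_j\wedge d\theta_j$. All $C^k$-norms refer to $g_0$. We take $dd^c=\frac{\I}{\pi}\partial\bar\partial$, so a Hermitian line bundle has curvature form $-dd^c\log|s|$ away from the zeros of a holomorphic section $s$. The Laplacian is $\Delta=\operatorname{div}\nabla$.
\end{Notation}

\section{Analytic backgrounds}\label{background}

\subsection{Heat semigroup estimates}

Let $M$ be a compact connected Riemannian manifold of real dimension $2n$ with $\mathrm{Ric}\geq0$, and let $\mu$ be its volume measure normalised to mass one. The Bishop-Gromov inequality says that $r^{-2n}\mu(B(p,r))$ is nonincreasing in $r$.

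The heat semigroup $P_\tau=e^{\tau\Delta}$ preserves positivity, constants and integrals. If $v\in L^1$ and $\Delta v\geq-a$ as distributions, for a constant $a$, then $P_\tau v+a\tau$ is nondecreasing in $\tau$. Hence
\begin{equation}\label{submean}
v\leq P_\tau v+a\tau\quad\text{a.e.}
\end{equation}
For $v\in W^{1,1}$ we have the Bakry-\'Emery estimate \cite[chapter 3]{BGL}
\begin{equation}\label{BE}
|\nabla P_\tau v|\leq P_\tau|\nabla v|.
\end{equation}
For nonzero $f\geq0$ in $L^1$, Li and Yau \cite{LiYau} proved
\begin{equation}\label{LY}
\frac{|\nabla P_\tau f|^2}{P_\tau f}\leq\partial_\tau P_\tau f+\frac n\tau P_\tau f,
\end{equation}
and deduced the Harnack inequality
\begin{equation}\label{Harnack}
P_\tau f(y)\leq2^ne^{d(y,p)^2/4\tau}P_{2\tau}f(p),\qquad y,p\in M.
\end{equation}

\begin{lem}\label{L1}
($L^1$-gradient bound) If $v\in W^{1,1}$ and $\Delta v\geq-a$, then
\[
\int_M|\nabla v|\,d\mu\leq C(n)\,a\diam(M).
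\]
\end{lem}

\begin{proof}
Approximating $v$ by $P_\epsilon v$, we may assume that $v$ is smooth, and we normalise $\max v=0$. Put $\tau_0=\diam(M)^2$. At a maximum point of $v$, (\ref{submean}) gives $P_{2\tau_0}(-v)\leq2a\tau_0$. By (\ref{Harnack}), $P_{\tau_0}(-v)\leq Ca\tau_0$ everywhere, so $\norm{v}_{L^1}\leq Ca\tau_0$. Also $\norm{\Delta v}_{L^1}\leq2a$, because $\Delta v\geq-a$ has mean zero.

Integrating (\ref{LY}) and applying Cauchy-Schwarz gives $\norm{\nabla P_\tau f}_{L^1}\leq\sqrt{n/\tau}\norm{f}_{L^1}$ for $f\geq0$, hence for all $f\in L^1$. Since $v=P_{\tau_0}v-\int_0^{\tau_0}P_\tau\Delta v\,d\tau$, we obtain
\[
\norm{\nabla v}_{L^1}\leq\sqrt{n/\tau_0}\norm{v}_{L^1}+2\sqrt{n\tau_0}\norm{\Delta v}_{L^1}\leq C(n)a\sqrt{\tau_0}.\qedhere
\]
\end{proof}

\subsection{Interior estimate for Ricci-flat metrics}

The next estimate goes back to Calabi and Yau. It is stated for the unit ball in \cite{HT}, and the general case follows by scaling.

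\begin{thm}\label{interior}
Let $\omega$ be a Ricci-flat K\"ahler metric on a Euclidean ball of radius $\rho$ in $\C^n$, with $\Lambda^{-1}\omega_0\leq\omega\leq\Lambda\omega_0$. On the concentric ball of radius $\rho/2$, the $k$-th derivatives of the coefficients of $\omega$ are bounded by $C(n,k,\Lambda)\rho^{-k}$.
\end{thm}

\subsection{Perturbation of special Lagrangian tori}

Recall that an $n$-dimensional submanifold is special Lagrangian if the K\"ahler form, and the imaginary part of a nonzero constant multiple of the holomorphic volume form, both restrict to zero on it. For a real symmetric matrix $A$ we write
\[
\omega_A=\frac{\I}{2}\sum A_{jk}\,d\zeta_j\wedge d\bar\zeta_k=\sum A_{jk}\,dx_j\wedge d\theta_k.
\]

\begin{lem}\label{perturb}
(cf.~\cite{McLean,Zhang}) Given $n$ and $\Lambda$, there are $0<r<\frac12$ and $\epsilon>0$ with the following property. On $\{|x|<4\}\times T^n$, let $\omega$ be an exact K\"ahler form, and let $\Omega'=(\I)^{-n}f\,d\zeta_1\wedge\ldots\wedge d\zeta_n$, where $f$ is holomorphic with mean one on the tori $\{y\}\times T^n$. Suppose that
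\[
\norm{\omega-\omega_A}_{C^2}<\epsilon,\qquad\norm{f-1}_{C^2}<\epsilon
\]
for some real symmetric $A$ with $\Lambda^{-1}\leq A\leq\Lambda$. Then for each $|y|<3$ there is a unique $\xi_y:T^n\to\R^n$ with mean zero and $\norm{\xi_y}_{C^{1,1/2}}\leq r$, such that $\omega$ and $\im\Omega'$ vanish on the graph $\{(y+\xi_y(\theta),\theta)\}$. Moreover $\xi_y(\theta)$ is smooth in $(y,\theta)$, and $|\partial_y\xi_y|\leq\frac12$.
\end{lem}

\begin{proof}
For $\xi\in C^{1,1/2}(T^n,\R^n)$ of mean zero and norm less than one, let $\mathcal{F}_y(\xi)$ be the pullback of $(\omega,\im\Omega')$ under $\theta\mapsto(y+\xi(\theta),\theta)$. Both forms are exact, the second because it is closed with zero period. So $\mathcal{F}$ is a smooth map into the Banach space of pairs consisting of an exact $2$-form and an exact $n$-form on $T^n$, of class $C^{0,1/2}$.

In the model case $\omega=\omega_A$, $f=1$, this map is independent of $y$ and equals
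\[
\xi\mapsto\big(d\alpha,\ \im\det(I-\I D\xi)\,d\theta\big),\qquad\alpha=\sum A_{jk}\xi_j\,d\theta_k,
\]
where $d\theta=d\theta_1\wedge\ldots\wedge d\theta_n$. It vanishes at $\xi=0$, with derivative $\mathcal{D}\xi=(d\alpha,(d^*\alpha)\,d\theta)$. Here $d^*$ refers to the flat metric $\sum A_{jk}d\theta_jd\theta_k$. By Hodge theory on the flat torus, $\mathcal{D}$ is an isomorphism, and $\norm{\mathcal{D}^{-1}}\leq C(n,\Lambda)$.

Comparing with the model, for $\norm{\xi}\leq r$ we have
\[
\norm{\mathcal{F}_y(0)}+\norm{\partial_y\mathcal{F}_y(\xi)}\leq C\epsilon,\qquad\norm{D\mathcal{F}_y(\xi)-\mathcal{D}}\leq C(\epsilon+r).
\]
Choose $r$ small, and then $\epsilon\ll r$. The map $\xi\mapsto\xi-\mathcal{D}^{-1}\mathcal{F}_y(\xi)$ is then a contraction of the closed $r$-ball, and $\xi_y$ is its fixed point. The implicit function theorem gives smooth dependence on $y$, with $\norm{\partial_y\xi_y}\leq C\epsilon\leq\frac12$.

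For joint smoothness, add a parameter $\vartheta\in T^n$ and pull back by $\theta\mapsto(y+\xi(\theta),\theta+\vartheta)$. The solution is $\xi_y(\cdot+\vartheta)$ by uniqueness, and it depends smoothly on $(y,\vartheta)$. Now evaluate it at $\theta=0$.
\end{proof}

\section{Geometry of the degeneration}\label{degeneration}

From now on $t\neq0$ is small, and we put
\[
\ell=|\log|t||,\qquad\omega=\ell^2\omega_{CY,t}\in\ell\,c_1(L),\qquad\text{so that}\quad\omega^n=(L^n)\,\ell^n\,d\mu_t.
\]
This rescaling does not change the special Lagrangians. Distances, balls and gradients on $X_t$ refer to the Riemannian metric $g$ of $\omega$. Constants are independent of $t$.

\subsection{Volume asymptote}\label{volume}

Each point of $\mathcal{X}_0$ is the centre of a coordinate polydisc on which $t=z_0\cdots z_k$ for some $k\leq n$, and
\[
\Omega_t=h\,z_0^{a_0}\cdots z_k^{a_k}\,d\log z_1\wedge\ldots\wedge d\log z_k\wedge dz_{k+1}\wedge\ldots\wedge dz_n,
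\]
with $h$ holomorphic and nowhere zero near the closed polydisc. On $X_t$, the variables $x_j=-\log|z_j|$, $0\leq j\leq k$, are bounded below and have sum $\ell$. They therefore range over a $k$-simplex of size comparable to $\ell$. After integrating out the other variables, $|\Omega_t\wedge\overline\Omega_t|$ has density comparable to $e^{-2\sum a_jx_j}$ on this simplex. So the mass of the polydisc is comparable to $\ell^n$ if its centre is a corner, and is $O(\ell^{n-1})$ otherwise.

At each corner $q$ we choose the local equations $z_1,\ldots,z_n$ to be \emph{rational functions} on $\mathcal{X}$, and put $z_0=t/(z_1\cdots z_n)$. Fix $c$ so large that the polydiscs $V_q=\{|z_j|<e^{-c}\}$ are as above and pairwise disjoint. Write $z_j=e^{-\zeta_j}$ for $1\leq j\leq n$, so $x_0=\ell-x_1-\ldots-x_n$. We regard
\[
V_{q,t}=V_q\cap X_t=\{x_0,\ldots,x_n>c\},\qquad U_{q,t}=\{x_0,\ldots,x_n>\sqrt\ell\}
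\]
as subsets of $\R^n\times T^n$. The rest of $\mathcal{X}_0$ is covered by finitely many polydiscs whose centres are not corners. Thus the total mass of $|\Omega_t\wedge\overline\Omega_t|$ is comparable to $\ell^n$, and
\begin{equation}\label{generic}
\mu_t\Big(\bigcup_qU_{q,t}\Big)=1-O(\ell^{-1/2}),
\end{equation}
\begin{equation}\label{det}
C^{-1}\omega_0^n\leq\omega^n\leq C\omega_0^n\quad\text{on }V_{q,t}.
\end{equation}

On $V_{q,t}$ we have $\Omega_t=\pm h\,d\zeta_1\wedge\ldots\wedge d\zeta_n$. By Stokes' theorem, the mean of $h$ on $\{y\}\times T^n$ is independent of $y$. Let $f_{q,t}$ be $h$ divided by this mean. The Taylor expansion of $h$ at $q$ shows that the mean tends to $h(q)\neq0$, and that
\begin{equation}\label{fclose}
\norm{f_{q,t}-1}_{C^2(\{x_0,\ldots,x_n\geq\sqrt\ell/2\})}\to0\quad\text{as }t\to0.
\end{equation}

\subsection{Diameter bound}

The following is the upper bound of \cite[Thm.~1.1]{LiTosatti}. We follow the proof given there, which uses ideas of Demailly-Peternell-Schneider \cite{DPS} and Yau.

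\begin{prop}\label{diameter}
$\diam(X_t,g)\leq C\ell$.
\end{prop}

\begin{proof}
Fix a corner $q$ and a K\"ahler form $\omega_{\mathcal{X}}$ on $\mathcal{X}$. For $1\leq j\leq n$, let $E_j$ be the component cut out by $z_j$, and $\sigma_j$ the canonical section of $\mathcal{O}(E_j)$. Choose a Hermitian metric with $|\sigma_j|=|z_j|$ on $V_q$, and put $\psi_j=\log|\sigma_j|$. On $X_t$ we have $|\psi_j|\leq C\ell$, and $\I\partial\bar\partial\psi_j$ is the restriction of a fixed smooth form. So for a large constant $C$,
\[
\hat\omega:=C\ell\,\omega_{\mathcal{X}}+\I\partial\bar\partial\sum\psi_j^2\ \geq\ 2\I\sum\partial\psi_j\wedge\bar\partial\psi_j\quad\text{on }X_t.
\]
The right side is semipositive, and equals $\omega_0$ on $V_{q,t}$. Hence
\[
\int_{V_{q,t}}\omega\wedge\omega_0^{n-1}\leq\int_{X_t}\omega\wedge\hat\omega^{n-1}=C^{n-1}\ell^n\int_{X_t}c_1(L)\wedge\omega_{\mathcal{X}}^{n-1}=C'\ell^n.
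\]
So $\tr_{\omega_0}\omega$ has bounded Euclidean average on the convex set $K\subset\C^n$ obtained from $V_{q,t}$ by taking $\theta\in(0,2\pi)^n$.

For $y,y'\in K$, measuring the straight segment gives
\[
d_g(y,y')\leq C\ell\int_0^1(\tr_{\omega_0}\omega)^{1/2}\big((1-\lambda)y+\lambda y'\big)\,d\lambda.
\]
Average over $K\times K$, integrating first in $y$ when $\lambda\leq\frac12$, and first in $y'$ otherwise. The change of variables costs a factor of at most $4^n$, so the average of $d_g$ is at most $C\ell$. Some ball $B(p,r)$ with $r=2C\ell$ therefore contains half of $K$. By (\ref{det}), $\mu_t(B(p,r))\geq c_0>0$.

If $d=d_g(p,p')>r$, then $B(p,r)\subset B(p',d+r)\setminus B(p',d-r)$. Bishop-Gromov gives
\[
c_0\leq1-\Big(\frac{d-r}{d+r}\Big)^{2n}\leq\frac{4nr}{d},
\]
so $d\leq4nr/c_0$.
\end{proof}

\section{Gradient estimate and SYZ fibration}\label{estimates}

\subsection{Gradient estimate for holomorphic sections}

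The next theorem makes no reference to the degeneration, and assumes no lower bound on volumes. It will be essential that $\Lambda_0$ does not depend on $R$.

\begin{thm}\label{gradient}
(Gradient estimate) Given $n$, $D>0$, $0<\delta<1$ and $R\geq1$, there are positive constants $\Lambda_0(n,D,\delta)$ and $b_0(n,D,\delta,R)$ with the following property. Let $(M,\omega)$ be a compact connected Ricci-flat K\"ahler manifold of complex dimension $n$, with normalised volume measure $\mu$. Let $s\not\equiv0$ be a holomorphic section of a Hermitian line bundle with curvature form $\frac{b}{2\pi}\omega$, where
\[
0<b\leq b_0,\qquad b\diam(M)\leq D.
\]
Then for all $p$ outside a set of $\mu$-measure at most $\delta$, the section $s$ has no zero on $B(p,R)$, and $|\nabla\log|s||\leq\Lambda_0$ there.
\end{thm}

\begin{proof}
Let $Z$ be the zero set of $s$, and put
\[
v=\log|s|,\qquad F=\sqrt{1+|\nabla v|^2}.
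\]
We have $\I\partial\bar\partial v=-\frac b2\omega$ on $M\setminus Z$. Locally $v$ is the sum of a plurisubharmonic function and a smooth function, so $v\in W^{1,1}$, and $\Delta v\geq-nb$ on $M$ as distributions. Lemma \ref{L1} gives
\begin{equation}\label{Fbound}
\int_MF\,d\mu\leq C_1=C_1(n,D).
\end{equation}

\medskip\noindent\emph{Step 1: a Bochner inequality.} We claim that, as distributions on all of $M$,
\begin{equation}\label{Bochner}
\Delta(v+\log F)\geq-nb-b^2.
\end{equation}
At a point of $M\setminus Z$, take normal coordinates with $\omega=\frac{\I}2\sum dw_j\wedge d\bar w_j$. Let subscripts denote covariant derivatives along the vectors $2\partial/\partial w_j$ and their conjugates, so that $\Delta\varphi=\sum\varphi_{j\bar j}$ and $|\nabla\varphi|^2=\sum|\varphi_j|^2$ for real $\varphi$. Put $Q=|\nabla v|^2$ and $H^2=\sum|v_{jk}|^2$. The tensor $v_{j\bar k}=-b\delta_{jk}$ is parallel and $\mathrm{Ric}=0$, so $\sum_kv_{jk\bar k}=0$. Therefore
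\[
Q_k=\sum_jv_{jk}v_{\bar j}-bv_k,\qquad\Delta Q=H^2+nb^2.
\]
By Cauchy-Schwarz,
\[
|\nabla Q|^2\leq\big(H\sqrt Q+b\sqrt Q\big)^2\leq(H^2+b^2Q)(1+Q).
\]
Hence
\[
2\Delta\log F=\frac{\Delta Q}{1+Q}-\frac{|\nabla Q|^2}{(1+Q)^2}\geq-\frac{b^2Q}{1+Q}\geq-b^2,
\]
which proves (\ref{Bochner}) on $M\setminus Z$.

Since $|s|$ is Lipschitz, the function
\[
W=v+\log F=\tfrac12\log\big(|s|^2+|\nabla|s||^2\big)
\]
is bounded above. It is integrable because $W\geq v$. For $\eta,N>0$, the function $\max(W+\eta v,-N)$ is constant near $Z$, so its distributional Laplacian is at least $-(1+\eta)nb-b^2$ on $M$. Letting $N\to\infty$ and then $\eta\to0$ proves the claim.

\medskip\noindent\emph{Step 2: comparison with the heat flow.} Put $\tau=R^2$, and take $b_0$ so small that $b^2\tau\leq\log2$. Define
\[
u=P_\tau v+nb\tau-v,
\]
so $u=+\infty$ exactly on $Z$. By (\ref{submean}), and because $P_\tau$ preserves integrals,
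\begin{equation}\label{usmall}
u\geq0,\qquad\int_Mu\,d\mu=nb\tau.
\end{equation}
Applying (\ref{submean}) to (\ref{Bochner}) gives $\log F\leq u+P_\tau\log F+b^2\tau$. By Jensen's inequality,
\begin{equation}\label{key}
F\leq2e^uP_\tau F\quad\text{on }M\setminus Z.
\end{equation}
The function $e^{-u}=|s|e^{-P_\tau v-nb\tau}$ is Lipschitz on $M$. By (\ref{BE}), (\ref{key}) and $u\geq0$,
\begin{equation}\label{Lip}
|\nabla e^{-u}|\leq e^{-u}\big(|\nabla v|+P_\tau|\nabla v|\big)\leq3P_\tau F\quad\text{a.e.}
\end{equation}

\medskip\noindent\emph{Step 3: the good points.} Let $\bar u(p)$ be the average of $u$ over $B(p,2R)$. If $d(p,y)<2R$, then $\mu(B(y,2R))\leq\mu(B(p,4R))\leq4^n\mu(B(p,2R))$. So Fubini's theorem and (\ref{usmall}) give $\int\bar u\,d\mu\leq4^nnb\tau$. By this, (\ref{Fbound}) and Markov's inequality, all $p$ outside a set of measure at most $\delta$ satisfy
\begin{equation}\label{good}
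P_{2\tau}F(p)\leq\frac{2C_1}{\delta},\qquad\bar u(p)\leq\frac{2\cdot4^nnR^2}{\delta}\,b.
\end{equation}
Fix such a $p$. By the Harnack inequality (\ref{Harnack}),
\[
P_\tau F\leq C_2:=2^{n+1}eC_1/\delta\quad\text{on }B(p,2R).
\]
Note that $C_2\geq1$ is independent of $R$.

Suppose $u(y)>1$ for some $y\in B(p,R)$. By (\ref{Lip}), we have $e^{-u}<e^{-1}+\frac1{10}<\frac12$ on the ball $B(y,\frac1{30C_2})$. This ball lies in $B(p,2R)$, which lies in $B(y,3R)$. So Bishop-Gromov gives
\[
\bar u(p)\geq(90C_2R)^{-2n}\log2.
\]
This contradicts (\ref{good}) if $b_0$ is small enough. Hence $u\leq1$ on $B(p,R)$. In particular this ball misses $Z$, and (\ref{key}) gives $|\nabla v|\leq2eC_2=:\Lambda_0$ on it.
\end{proof}

\subsection{Metric estimate in the generic region}

We return to $X_t$. For $p\in U_{q,t}$, let $N_p=\{|x-x(p)|<4\}\times T^n$.

\begin{prop}\label{flat}
(Almost flatness) Given $0<\delta<1$, there is $\Lambda$ such that the following holds for every $\epsilon>0$, once $t$ is small depending on $\delta$ and $\epsilon$. There are sets $G_q\subset U_{q,t}$ with $\mu_t(\bigcup_qG_q)\geq1-\delta$, such that for each $p\in G_q$ the form $\omega$ is exact on $N_p$, and
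\[
\norm{\omega-\omega_A}_{C^2(N_p)}<\epsilon
\]
for some real symmetric matrix $A=A(p,t)$ with $\Lambda^{-1}\leq A\leq\Lambda$.
\end{prop}

\begin{proof}
Since $L$ is ample on $X$, the rational functions chosen at a corner $q$ can be written as
\[
z_j=s_{q,j}/s_{q,0},\qquad1\leq j\leq n,
\]
with nonzero sections $s_{q,0},\ldots,s_{q,n}\in H^0(X,L^{m})$. We use the same $m$ for all corners. For small $t$, none of these sections vanishes identically on $X_t$. By the $\partial\bar\partial$-lemma, $L^m|_{X_t}$ has a Hermitian metric with curvature form $\frac m\ell\omega$. In the notation of Theorem \ref{gradient}, $b=2\pi m/\ell$ tends to zero, and $b\diam(X_t)$ is bounded by Proposition \ref{diameter}.

Apply Theorem \ref{gradient} to each of these finitely many sections, with exceptional sets of total measure at most $\delta/2$, and use (\ref{generic}). We obtain a constant $\Lambda_0$, and for every $R\geq1$ and all $t$ small depending on $R$, sets $G_q\subset U_{q,t}$ of total measure at least $1-\delta$, such that
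\[
s_{q,j}\neq0,\quad|\nabla\log|s_{q,j}||\leq\Lambda_0\quad\text{on }B(p,R),\qquad p\in G_q,\ 0\leq j\leq n.
\]

Fix $p\in G_q$. On $B(p,R)\cap V_{q,t}$ we have $|\nabla x_j|\leq2\Lambda_0$ for $j\geq1$, and so $|\nabla x_0|\leq2n\Lambda_0$. Follow a geodesic of length less than $R$ from $p$. As long as it stays in $V_{q,t}$, every $x_j$ is at least $\sqrt\ell-2n\Lambda_0R$, which exceeds $\sqrt\ell/2$ for small $t$. Since $\{x_0,\ldots,x_n\geq\sqrt\ell/2\}$ is a compact subset of $V_{q,t}$, the geodesic never leaves it. Thus $B(p,R)\subset V_{q,t}$.

As $\zeta_j$ is holomorphic, $|\nabla\theta_j|=|\nabla x_j|$. So $\tr_gg_0\leq8n\Lambda_0^2$ on $B(p,R)$, which bounds the eigenvalues of $g$ relative to $g_0$ from below. Their product is bounded above by (\ref{det}). Hence
\begin{equation}\label{equiv}
\Lambda^{-1}\omega_0\leq\omega\leq\Lambda\omega_0\quad\text{on }B(p,R),
\end{equation}
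with $\Lambda$ independent of $R$.

By (\ref{equiv}), a straight segment from $p$ of $g_0$-length less than $\rho=R/\sqrt\Lambda$ cannot reach the boundary of $B(p,R)$. So $B(p,R)$ contains the $g_0$-ball of radius $\rho$ about $p$. Pull $\omega$ back to the Euclidean ball of radius $\rho$ in $\C^n$ covering it, and apply Theorem \ref{interior} with $k=1,2$. Every point of $N_p$ is within $g_0$-distance $4+\pi\sqrt n$ of $p$. For large $R$ we therefore have $N_p\subset B(p,R)$, and
\[
\Big\lVert\omega-\frac{\I}{2}\sum H_{jk}\,d\zeta_j\wedge d\bar\zeta_k\Big\rVert_{C^2(N_p)}\leq\frac{C(n,\Lambda)}{R},
\]
where $(H_{jk})$ is the Hermitian matrix of $\omega$ at $p$.

On $N_p$ the form $\omega=-\frac\ell mdd^c\log|s_{q,0}|$ is exact. The constant form above restricts to $-\frac12\sum\im H_{jk}\,d\theta_j\wedge d\theta_k$ on $\{x(p)\}\times T^n$. Integrating over the coordinate $2$-tori gives $|\im H_{jk}|\leq C(n,\Lambda)/R$. It remains to take $A_{jk}=\re H_{jk}$, and to fix $R$ large depending on $\Lambda$ and $\epsilon$.
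\end{proof}

\subsection{SYZ fibration}

\begin{proof}[Proof of Theorem \ref{main}]
Given $\delta$, take $\Lambda$ from Proposition \ref{flat}, then $r$ and $\epsilon$ from Lemma \ref{perturb}, and then $t$ small. Fix a corner $q$. On $V_{q,t}$ the form
\[
\Omega'=(\I)^{-n}f_{q,t}\,d\zeta_1\wedge\ldots\wedge d\zeta_n
\]
is a nonzero constant multiple of $\Omega_t$. By Proposition \ref{flat} and (\ref{fclose}), Lemma \ref{perturb} applies to $(\omega,\Omega')$ on $N_p$ for every $p\in G_q$. It gives maps $\xi_y$ for $|y-x(p)|<3$. The conditions characterising $\xi_y$ involve neither $p$ nor $A$, so different points $p$ give the same $\xi_y$.

Let $B_q\subset\R^n$ be the union of the open unit balls about the points $x(p)$, $p\in G_q$. Define the smooth map
\[
\Phi_q:B_q\times T^n\to V_{q,t},\qquad\Phi_q(y,\theta)=(y+\xi_y(\theta),\theta).
\]
We use the bounds $|\xi_y|<\frac12$ and $|\partial_y\xi_y|\leq\frac12$ three times.
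\begin{itemize}
\item $\Phi_q$ is a local diffeomorphism, because $I+\partial_y\xi_y$ is invertible.

\item $\Phi_q$ is injective. If $\Phi_q(y,\theta)=\Phi_q(y',\theta)$, then $|y-y'|<1$, so $y$ and $y'$ lie within distance $2$ of a single $x(p)$. Hence $|y-y'|=|\xi_y(\theta)-\xi_{y'}(\theta)|\leq\frac12|y-y'|$.

\item The image of $\Phi_q$ contains $G_q$. For $p=(x,\theta)\in G_q$, the map $y\mapsto x-\xi_y(\theta)$ is a contraction of $\{|y-x|\leq\frac12\}$, and its fixed point satisfies $\Phi_q(y,\theta)=p$.
\end{itemize}
So the image of $\Phi_q$ is an open set containing $G_q$, fibred over $B_q$ by the special Lagrangian tori $\Phi_q(\{y\}\times T^n)$. The images for different corners are disjoint, and their union has $\mu_t$-measure at least $1-\delta$.
\end{proof}

\begin{rmk}
As in \cite{LiNA}, the fibration is built one corner at a time. Classical Hodge theory shows that a single phase serves for all corners. The phase at $q$ is the argument of the nonzero period $\int_{T_q}\Omega_t$, where $T_q=\{y\}\times T^n\subset V_{q,t}$. This torus is a fibre of the logarithm map from $X_t$ to the dual complex $\Delta_{\mathcal{X}}$ \cite{BJ}, over an interior point of an $n$-simplex. So its Poincar\'e dual is pulled back from $H^n(\Delta_{\mathcal{X}},\R)$. That group is the weight zero part of the limit mixed Hodge structure on $H^n(X_t)$ \cite{Morrison}. It is isomorphic to the graded piece of weight $2n$, which has type $(n,n)$, so its dimension is at most $h^{n,0}(X_t)=1$. The classes $[T_q]$ are therefore real multiples of one another, and the phases agree once the fibres are suitably oriented.
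\end{rmk}

\section{Further directions}\label{further}

The NA method gives information beyond Theorem \ref{main} which we do not recover. It shows that the CY metrics are asymptotic to the semiflat metric of one real MA solution, over an open subset of the essential skeleton that is independent of $t$ \cite{LiNA,LiVal}. Our argument does not compare the matrices $A(p,t)$ at distant points or for different $t$, and says nothing about the shape of the bases $B_q$.

The reason is that Theorem \ref{gradient} controls balls of fixed radius, while the faces of the skeleton have size comparable to $\ell$. We do not know whether the theorem remains true with $R$ equal to a small multiple of $b^{-1}$. That would give a direct proof that $\omega_{CY,t}$ itself has bounded curvature on a set of almost full measure.

\end{document}
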